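\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\canarrow}{\xrightarrow{\rm can}}
\newcommand{\NN}{\mathbb N}
\newcommand{\bfg}{\mathbf G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ent}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A canonical Ramsey theorem in random graphs]{A canonical Ramsey theorem in random graphs and a sharp threshold for long cycles}
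\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Erd\H{o}s and Rado, every edge colouring of a large complete graph contains a monochromatic copy of a given graph $H$, a rainbow copy of $H$, or all lexicographic copies of $H$. We show that, for every $H$, the random graph $\bfg(n,p)$ has this property asymptotically almost surely once $p\geq Cn^{-1/m_2(H)}$. This confirms a conjecture of Alvarado, Kohayakawa, Morris and Mota, who treated even cycles up to a logarithmic factor. The result extends to all uniform hypergraphs and gives the right order of magnitude of canonical copies. For cycles of length at least $11$ we also prove that the threshold is sharp.
\end{abstract}

\maketitle

\section{Introduction}

If the edges of a large complete graph may be coloured with any number of colours, then monochromatic copies of a fixed graph $H$ are easy to avoid. There is, however, a short list of colour patterns which cannot all be avoided. This paper concerns the density at which a random graph begins to behave in the same way. We use the terminology of Alvarado, Kohayakawa, Morris and Mota~\cite{AKMM}.

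\begin{definition}[Canonical colour pattern]
Let $\sigma$ be an ordering of the vertices of a graph $H$. An edge colouring of $H$ is \emph{canonical with respect to $\sigma$} if it is
\begin{enumerate}[label={\rm(\roman*)}]
\item \emph{monochromatic}: all edges have the same colour;
\item \emph{rainbow}: no two edges have the same colour; or
\item \emph{lexicographic}: two edges have the same colour if and only if they have the same first vertex under $\sigma$.
\end{enumerate}
\end{definition}

\begin{definition}[The canonical Ramsey property]
We write $G\canarrow H$ if, whichever colouring $\chi\colon E(G)\to\NN$ and ordering $\sigma$ of $V(H)$ are chosen, some copy of $H$ in $G$ is canonical with respect to $\sigma$.
\end{definition}

Erd\H{o}s and Rado worked with ordered $k$-uniform hypergraphs, or $k$-graphs. Let $H$ be a $k$-graph with a vertex ordering $\sigma$. For $e\in E(H)$ and $I\subseteq[k]$, let $e_I$ consist of the vertices that occupy the positions in $I$ when $e$ is ordered by $\sigma$. Given a $k$-graph $G$ on $[n]$ with an edge colouring $\chi$, we call an embedding $\phi\colon H\to G$ \emph{$(\sigma,I)$-canonical} if it is increasing with respect to $\sigma$ and
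\[
\chi(\phi(e))=\chi(\phi(f))\iff e_I=f_I\qquad\text{for all }e,f\in E(H).
\]

\begin{theorem}[Erd\H{o}s--Rado~\cite{ER}]\label{thm:ER}
For all $k$ and $m$ there is $n_0$ such that every edge colouring of $K^{(k)}_{n_0}$ admits a $(<,I)$-canonical embedding of $K^{(k)}_m$ for some $I\subseteq[k]$.
\end{theorem}

For graphs, $I=\emptyset$ gives the monochromatic pattern and $I=\{1,2\}$ the rainbow one. The sets $\{1\}$ and $\{2\}$ give the lexicographic patterns of an ordering and of its reverse. Hence $K_n\canarrow H$ for all large $n$.

\subsection{Ramsey properties of random graphs}
A function $\hat p=\hat p(n)$ is a \emph{threshold} for an increasing graph property if the binomial random graph $\bfg(n,p)$ asymptotically almost surely (a.a.s.) lacks the property when $p=o(\hat p)$ and a.a.s.\ has it when $p=\omega(\hat p)$. The threshold is \emph{sharp} if, for every $\eps>0$, these conclusions already hold for $p\leq(1-\eps)\hat p$ and $p\geq(1+\eps)\hat p$. For a $k$-graph $H$ with at least two edges, put
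\[
m_k(H):=\max\left\{\frac{e(F)-1}{v(F)-k}:F\subseteq H,\ v(F)>k\right\}.
\]
As usual, $G\to(H)_r$ means that every $r$-colouring of $E(G)$ contains a monochromatic copy of $H$.

\begin{theorem}[R\"odl--Ruci\'nski~\cite{RR93,RR95}]\label{thm:RR}
If $r\geq2$ and $H$ is not a star forest, then $n^{-1/m_2(H)}$ is a threshold for $\bfg(n,p)\to(H)_r$. If $H$ is a cycle, then there is $c>0$ such that this property a.a.s.\ fails for $p\leq cn^{-1/m_2(H)}$.
\end{theorem}

Friedgut, R\"odl, Ruci\'nski and Tetali~\cite{FRRT} proved that this threshold is sharp for $H=K_3$ and $r=2$. Following work of Schacht and Schulenburg~\cite{SS}, sharpness was established by Friedgut, Kuperwasser, Samotij and Schacht~\cite{FKSS} for every fixed $r$ and a class of graphs that includes all cycles and cliques.

\subsection{The canonical Ramsey property in random graphs}
The main result of~\cite{AKMM} is that a.a.s.\ $\bfg(n,p)\canarrow C_{2k}$ when $p=\omega(n^{-1/m_2(C_{2k})}\log n)$. Its authors conjectured that the logarithm is unnecessary and, more generally, that $n^{-1/m_2(H)}$ is the threshold for every connected $H$ other than a star or a triangle. Our first theorem proves this.

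\begin{theorem}\label{thm:graphs}
For every graph $H$ with at least two edges there is $C>0$ such that if $p\geq Cn^{-1/m_2(H)}$, then a.a.s.
\[
\bfg(n,p)\canarrow H.
\]
If $H$ has no isolated vertices and is neither a star forest nor a triangle, then $n^{-1/m_2(H)}$ is a threshold for this property.
\end{theorem}

The excluded graphs are covered by known results. Every colouring of a triangle is canonical, so the threshold for $K_3$ is $1/n$. Every forest $H$ has an ordering whose lexicographic pattern is rainbow, so for forests the property simply asks for a monochromatic or a rainbow copy of $H$. That threshold was determined, in some cases implicitly, by Collares, Kohayakawa, Moreira and Mota~\cite{CKMM}.

For long cycles, even or odd, we narrow the transition further, from a constant factor to a factor of $1+o(1)$.

\begin{theorem}\label{thm:sharp}
For every $\ell\geq11$ there is a function $\hat p=\Theta(n^{-1+1/(\ell-1)})$ such that, for every $\eps>0$,
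\[
\lim_{n\to\infty}\PP\big[\bfg(n,p)\canarrow C_\ell\big]=
\begin{cases}0&\text{if }p\leq(1-\eps)\hat p,\\ 1&\text{if }p\geq(1+\eps)\hat p.\end{cases}
\]
\end{theorem}

We deduce Theorem~\ref{thm:graphs} from the following counting version of Theorem~\ref{thm:ER} in the binomial random $k$-graph $\bfg^{(k)}(n,p)$.

\begin{theorem}\label{thm:hyper}
For every $k\geq2$ and every $k$-graph $H$ with at least two edges there are $C,c>0$ such that, if $p\geq Cn^{-1/m_k(H)}$, then the following holds with probability at least $1-\exp(-cpn^k)$. For every edge colouring of $\bfg^{(k)}(n,p)$ there is $I\subseteq[k]$ such that, for every ordering $\sigma$ of $V(H)$, the number of $(\sigma,I)$-canonical embeddings of $H$ is at least $cp^{e(H)}n^{v(H)}$.
\end{theorem}

Up to the value of $c$, the number of embeddings is best possible, and so is the failure probability when $p\leq1/2$. For $m\geq k+2$, every canonical pattern of $K_m^{(k)}$ other than the monochromatic one has at least three colours. Together with the $0$-statement for $2$-colourings~\cite{NPSS}, Theorem~\ref{thm:hyper} therefore shows that $n^{-1/m_k(H)}$ is the canonical Ramsey threshold for these cliques.

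\begin{remark}
We do not prove sharpness for $4\leq\ell\leq10$ or for graphs other than cycles. We also do not show that $\hat p\,n^{1-1/(\ell-1)}$ converges, a question which is raised in~\cite{FKSS} already for a fixed number of colours. For $5\leq\ell\leq10$, the only missing ingredient is the deterministic Lemma~\ref{lem:lists}.
\end{remark}

\subsection{Related works}
The closest earlier results are those of~\cite{AKMM} and of Kam\v{c}ev and Schacht~\cite{KS}, who proved Theorem~\ref{thm:graphs} for cliques. As explained in~\cite{AKMM}, the method of~\cite{KS} gives some canonical copy of any strictly balanced graph, but it does not give all the lexicographic patterns. For colourings drawn from bounded lists fixed in advance, canonical copies of arbitrary graphs and hypergraphs were found in~\cite{AKMMlist}, where it is also noted that the approach of~\cite{KS} does not extend to hypergraphs.

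In the integers, a sparse canonical van der Waerden theorem was proved by Alvarado, Kohayakawa, Morris, Mota and Ortega~\cite{AKMMO}, and again by Allen, B\"ottcher, Lada and Mergoni Cecchelli~\cite{ABLM}. Lou, Wang, Wu and Yan~\cite{LWWY} extended it to partition regular systems. These three proofs merge small colour classes in order to obtain a bounded palette.

\subsection{Proof components}
We also merge colours, but we merge all of them, at random. This reduces Theorem~\ref{thm:hyper} to an asymptotically tight counting statement for boundedly many colours. That statement is a one-sided form of the transference principles of Conlon and Gowers~\cite{CG} and of~\cite{ABLM}. We give a short direct proof of it, modelled on the greedy sampling arguments of Goldreich, Goldwasser and Ron~\cite{GGR} and of Barak, Hardt, Holenstein and Steurer~\cite{BHHS}. Our use of Harris's inequality to obtain an exponentially small failure probability follows Sp\"ohel, Steger and Warnke~\cite{SSW}.

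The proof of Theorem~\ref{thm:sharp} starts, as do~\cite{FRRT,SS,FKSS}, from Friedgut's criterion. The view of the resulting extension problem as a list colouring problem comes from~\cite{FKSS}. To this we add a correlation argument, which turns one booster into a whole set of boosters, and a normal form for colourings with arbitrarily many colours. In place of hypergraph containers we use a variant of the entropy pinning argument of Montanari~\cite{Mon} and of Raghavendra and Tan~\cite{RT}.

\subsubsection*{Organisation}
Section~\ref{sec:prelims} contains notation and standard tools. In Section~\ref{sec:overview} we state four lemmas and derive all three theorems from them. The lemmas are proved in Sections~\ref{sec:transfer}--\ref{sec:extend}. Of these sections, only Section~\ref{sec:transfer} is needed for Theorems~\ref{thm:graphs} and~\ref{thm:hyper}.

\section{Preliminaries}\label{sec:prelims}

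\subsection{Notation}
We identify graphs with their edge sets. The \emph{pattern} of a colouring is the partition into its colour classes. A \emph{cherry} is a path with two edges. For a finite set $V$, the random set $V_p$ contains each element independently with probability $p$. We write $\one[\cdot]$ for indicators and $\Ent$ for Shannon entropy, with natural logarithms. Rounding is ignored where it is harmless.

\subsection{Probabilistic tools}
Harris's inequality says that two increasing events, or two decreasing events, in $V_p$ are positively correlated. We use Chernoff's bounds, in particular $\PP[X\leq\Ex X-t]\leq\exp(-t^2/(2\Ex X))$ for a sum $X$ of independent $[0,1]$-valued variables; see~\cite{JLR}. If $f$ changes by at most $1$ when one element is added or removed, then by~\cite{McD}
\begin{equation}\label{eq:bd}
\PP\big[|f(V_p)-\Ex f(V_p)|\geq t\big]\leq2\exp\left(-\frac{t^2}{2p|V|+2t/3}\right).
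\end{equation}
For an increasing event in $V_p$, Russo's formula says that the derivative of its probability in $p$ equals the expected number of pivotal elements. By the Efron--Stein inequality, the variance of its indicator is at most $p$ times this number.

\subsection{Paths and cycles in random graphs}
For fixed $\ell\geq3$ we put
\begin{equation}\label{eq:scales}
p_0:=n^{-1+1/(\ell-1)},\qquad D:=p_0n^2\qquad\text{and}\qquad s:=n^{1/(10\ell)}.
\end{equation}
For a family $\cQ$ of $\ell$-cycles in $K_n$, let $d(\cQ)$ be the proportion of all $\ell$-cycles of $K_n$ that belong to $\cQ$. Let $\nu_G(\cQ)$ be the largest number of edge-disjoint members of $\cQ$ contained in a graph $G$.

\begin{lemma}\label{lem:RG}
Let $p=\Theta(p_0)$ and $\bfg\sim\bfg(n,p)$, and let $n$ be large.
\begin{enumerate}[label={\rm(\arabic*)}]
\item\label{RG:typ} A.a.s.\ $\bfg$ has maximum degree at most $2pn$, it has $O(D)$ cycles of length $\ell$, and any two of its vertices are joined by at most $s$ paths with $\ell-1$ edges.
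\item\label{RG:low} For every $\zeta>0$ there is $\gamma>0$ such that $\PP[\nu_\bfg(\cQ)<\gamma D]\leq e^{-\gamma D}$ whenever $d(\cQ)\geq\zeta$.
\item\label{RG:up} For all $\gamma,K>0$ there is $\zeta'>0$ such that $\PP[\nu_\bfg(\cQ)\geq\gamma D]\leq e^{-KD}$ whenever $d(\cQ)\leq\zeta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ count the paths with $\ell-1$ edges between two given vertices. We claim that $\Ex X^j=O(1)$ for every fixed $j$. To see this, add $j$ such paths one at a time. The new edges of each path split into segments with old ends and new interior vertices. A segment with $i\leq\ell-1$ edges contributes a factor of at most $n^{i-1}p^i=O(1)$, and there are boundedly many ways in which the paths can intersect. This proves the claim.

Markov's inequality with $j$ large and a union bound now give the statement about paths in~\ref{RG:typ}. The case $j=2$ shows that the expected number of pairs of $\ell$-cycles with a common edge is $O(D)$. The expected number of $\ell$-cycles is $\Theta(D)$, so Chebyshev's inequality gives the statement about cycles. The degree bound follows from Chernoff's bound.

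For~\ref{RG:low}, keep each member of $\cQ$ in $\bfg$ with a small constant probability, and then discard one cycle from each retained pair with a common edge. This shows that $\Ex\nu_\bfg(\cQ)=\Omega(D)$, and we apply~\eqref{eq:bd}. For~\ref{RG:up}, let $\mu=O(\zeta'D)$ be the expected number of members of $\cQ$ in $\bfg$. As observed by Erd\H{o}s and Tetali~\cite{ET}, a union bound gives $\PP[\nu_\bfg(\cQ)\geq j]\leq\mu^j/j!\leq(e\mu/j)^j$. We take $j=\gamma D$.
\end{proof}

\subsection{Coarse thresholds}
We need the following weak form of Friedgut's criterion~\cite{Fri99}; see~\cite[Theorem~2.4]{Fri05} and also~\cite{SS}.

\begin{theorem}[Friedgut]\label{thm:Fri}
Let $\cR$ be a non-trivial increasing graph property without a sharp threshold. Then there are $\alpha,\eps>0$, a graph $B$, a function $p=p(n)$ and an infinite set of values of $n$ along which the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
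\item\label{Fri:1} $\alpha<\PP[\bfg(n,p)\in\cR]<1-\alpha$, and $\bfg(n,p)$ contains a copy of $B$ with probability at least $\alpha$.
\item\label{Fri:2} Every property that $\bfg(n,p)$ has a.a.s.\ contains, for infinitely many $n$, a graph $Z$ on $[n]$ with
\[
\PP[Z\cup h(B)\in\cR]\geq\alpha\qquad\text{and}\qquad\PP[Z\cup\bfg(n,\eps p)\notin\cR]\geq\alpha,
\]
where $h\colon V(B)\to[n]$ is a uniformly random injection.
\end{enumerate}
\end{theorem}

\section{Proof overview}\label{sec:overview}

\subsection{Locating the threshold}
Suppose that we map the colours of an arbitrary colouring to $[q]$ at random. This changes the pattern of only an $O(1/q)$ proportion of the copies of $H$. In the complete graph, on the other hand, a proportion $\alpha>0$ of the copies is canonical, and $\alpha$ does not depend on $q$. So it is enough to transfer this proportion to $q$-colourings of the random graph with an arbitrarily small additive loss. The argument works in the following general setting.

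\begin{definition}[Spread family]
Let $V$ be a set of size $N$ and let $\cS$ be a finite non-empty family, with repetitions allowed, of $r$-tuples of distinct elements of $V$. For $A\subseteq V$, let $\pi(A)$ be the proportion of tuples in $\cS$ that contain all elements of $A$. We call $\cS$ \emph{$(K,\tau)$-spread} if $\pi(A)\leq K\tau^{|A|-1}/N$ for every non-empty $A$.
\end{definition}

A \emph{pattern weight} $w$ assigns to each $x\in\cS$ a function $w_x\colon\NN^r\to[0,1]$ whose value depends only on which of its arguments are equal. For a colouring $\chi$ of a set $R\subseteq V$, we write
\[
w(\chi):=\frac1{|\cS|}\sum_{x\in\cS:\ x_1,\dots,x_r\in R}w_x\big(\chi(x_1),\dots,\chi(x_r)\big).
\]

\begin{lemma}[Transference of colour patterns]\label{lem:transfer}
For all $r\geq2$ and $K,\eps>0$ there are $C,c>0$ with the following property. Let $\cS$ be $(K,\tau)$-spread, and let $w$ be a pattern weight such that $w(g)\geq\alpha$ for every $g\colon V\to\NN$. If $C\tau\leq p\leq1$, then with probability at least $1-e^{-cpN}$ every $\chi\colon V_p\to\NN$ satisfies $w(\chi)\geq(\alpha-\eps)p^r$.
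\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $e_1,\dots,e_r$ be the edges of $H$, let $m=v(H)$ and let $V=\binom{[n]}k$. Let $\cS$ contain one tuple $(\phi(e_1),\dots,\phi(e_r))$ for each injection $\phi\colon V(H)\to[n]$. If a non-empty $A\subseteq V$ covers $u$ vertices, then $\pi(A)\leq(m/n)^u$. Moreover, $\pi(A)=0$ unless $A$ is a copy of a subgraph of $H$, in which case $u\geq k+(|A|-1)/m_k(H)$. Thus $\cS$ is $(m^m,n^{-1/m_k(H)})$-spread.

Fix an ordering $\sigma_I$ of $V(H)$ for each $I\subseteq[k]$. Give $\phi$ weight $1$ if it is $(\sigma_I,I)$-canonical for some $I$, and weight $0$ otherwise. This is a pattern weight. By Theorem~\ref{thm:ER}, in any colouring of $V$, every set of $n_0$ vertices contains the image of an injection of weight $1$. Averaging over these sets shows that we may take $\alpha=n_0^{-m}$.

Apply Lemma~\ref{lem:transfer} with $\eps=\alpha/2$ to each of the boundedly many choices of $(\sigma_I)_{I\subseteq[k]}$. With probability $1-e^{-\Omega(pn^k)}$, for every colouring and every such choice there is an $I$ with at least $2^{-k-1}\alpha p^r|\cS|$ embeddings that are $(\sigma_I,I)$-canonical. If some colouring had, for every $I$, an ordering with fewer canonical embeddings than this, then taking these orderings as the $\sigma_I$ would give a contradiction. As $|\cS|=\Theta(n^m)$, the theorem follows.
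\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
The first assertion follows from Theorem~\ref{thm:hyper} with $k=2$. When $I=\{2\}$, we use an embedding for the reverse of the required ordering.

For the second assertion, order each component of $H$ so that every vertex but the last has a later neighbour. The number of colours in the resulting lexicographic pattern is $v(H)$ minus the number of components. This is at least $3$ unless $H$ is $K_2$, $2K_2$, $K_{1,2}$ or $K_3$. So a $2$-colouring without a monochromatic $H$ contains no copy of $H$ that is canonical for this ordering. By Theorem~\ref{thm:RR}, such a colouring a.a.s.\ exists when $p=o(n^{-1/m_2(H)})$.
\end{proof}

\subsection{Sharpness}\label{sec:sharpoverview}
Here and in Sections~\ref{sec:boost}--\ref{sec:extend}, we fix $\ell\geq11$ and an ordering $\sigma$ of $V(C_\ell)$, and we use the notation~\eqref{eq:scales}. An edge colouring is \emph{good} if no $\ell$-cycle in it is canonical with respect to $\sigma$. Let $\cR=\cR_\sigma$ be the property of having no good colouring. The rainbow and lexicographic patterns of $C_\ell$ have more than two colours. Hence Theorems~\ref{thm:RR} and~\ref{thm:graphs} give $c_0,c_1>0$ with
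\begin{equation}\label{eq:window}
\PP[\bfg(n,c_0p_0)\in\cR]\to0\qquad\text{and}\qquad\PP[\bfg(n,c_1p_0)\in\cR]\to1.
\end{equation}
Call a graph $B$ \emph{sparse} if $e(B')\leq\frac{\ell-1}{\ell-2}v(B')$ for all $B'\subseteq B$.

If $\cR$ has no sharp threshold, then Theorem~\ref{thm:Fri} supplies many copies of a sparse graph $B$, each of which destroys all good colourings of a typical graph $Z$. We first show that there are even many large vertex sets in which \emph{every} copy of $B$ has this effect.

\begin{definition}[Booster set]
A set $W\subseteq[n]$ is a \emph{$B$-booster set} for a graph $Z$ on $[n]$ if $Z\cup h(B)\in\cR$ for every injection $h\colon V(B)\to W$. We call $Z$ \emph{$(B,M,p',\beta)$-critical} if it has at least $\beta\binom nM$ such sets of size $M$ and $\PP[Z\cup\bfg(n,p')\notin\cR]\geq\beta$.
\end{definition}

\begin{lemma}\label{lem:boost}
If $\cR$ has no sharp threshold, then there is a sparse graph $B$ with the following property. For every $M\geq v(B)$ there are $\beta>0$ and $p,p'=\Theta(p_0)$ such that, for infinitely many $n$, the graph $\bfg(n,p)$ is $(B,M,p',\beta)$-critical with probability at least $\beta$.
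\end{lemma}

Since $M$ is chosen after $B$, we can apply Ramsey's theorem inside a booster set. Given lists of colours $\cL(e)$ on its edges, call a graph \emph{$\cL$-colourable} if it has a good colouring from these lists.

\begin{lemma}\label{lem:lists}
For every sparse graph $B$ there is $M\geq\max\{\ell,v(B)\}$ such that the following holds for every assignment $\cL$ of lists to the edges of $K_M$. If each $\ell$-cycle of $K_M$ is $\cL$-colourable on its own, then some copy of $B$ in $K_M$ is $\cL$-colourable.
\end{lemma}

A good colouring of $Z$ gives each further pair of vertices a list of admissible colours. If $Z$ often survives the addition of $\bfg(n,p')$, then almost all $\ell$-cycles of $K_n$ should be colourable from such lists. Lemma~\ref{lem:lists} then leaves no room for booster sets. The last lemma makes this precise.

\begin{lemma}\label{lem:extend}
Let $B$ and $M$ be as in Lemma~\ref{lem:lists}, let $\beta>0$ and let $p,p'=\Theta(p_0)$. Then a.a.s.\ $\bfg(n,p)$ is not $(B,M,p',\beta)$-critical.
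\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Suppose that $\cR_\sigma$ has no sharp threshold. Take $B$ from Lemma~\ref{lem:boost} and then $M$ from Lemma~\ref{lem:lists}. The conclusions of Lemmas~\ref{lem:boost} and~\ref{lem:extend} contradict each other. So each $\cR_\sigma$ has a sharp threshold $\hat p_\sigma$, which is $\Theta(p_0)$ by~\eqref{eq:window}. Since $G\canarrow C_\ell$ if and only if $G\in\cR_\sigma$ for all $\sigma$, we can take $\hat p=\max_\sigma\hat p_\sigma$.
\end{proof}

\section{Colour patterns in random sets}\label{sec:transfer}

After merging colours, we split the random set into $L$ parts. We then replace the parts one at a time by colourings of the whole of $V$, barely increasing the weight at each step. Each replacement is computed from a small sample of the random set, and this keeps the union bound small.

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
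We may assume that $\eps<1\leq K$. Set
\[
q=L=\lceil16r^2/\eps\rceil,\qquad\eta=\frac{\eps}{8L},\qquad\kappa=4\cdot8^rK^2,\qquad\lambda=\frac\kappa\eta,\qquad c'=\frac{\eta^2}{16L\lambda^2}.
\]
Choose $\delta>0$ so small that $L\delta\lambda\leq\eta/2$ and $(e2^Lq/\delta)^{L\delta}\leq e^{c'}$. Put $\gamma=\delta\eta/2$, and let $C$ be large in terms of all these constants. Summing the spread condition over all pairs $A$ gives $K\tau N\geq1$, so $pN\geq C/K$ is large.

Let $R=V_p$. Give each element of $R$ an independent uniform \emph{label} in $[L]$, and let $R_i$ be the set of elements with label $i$. Each $R_i$ is distributed as $V_{p/L}$.

For functions $f_i\colon V\times[q]\to[0,\infty)$, define
\begin{align*}
\Lambda(f_1,\dots,f_r)&=\frac1{|\cS|}\sum_{x\in\cS}\sum_{a\in[q]^r}w_x(a)\prod_{j=1}^rf_j(x_j,a_j),\\
\Phi(f_1,\dots,f_L)&=L^{-r}\sum_{\iota}\Lambda(f_{\iota(1)},\dots,f_{\iota(r)}),
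\end{align*}
where $\iota$ runs over the injections $[r]\to[L]$. Write $\langle f,\varphi\rangle=\frac1N\sum_{v,a}f(v,a)\varphi(v,a)$. If all arguments of $\Phi$ but the $i$th are fixed, then $\Phi$ equals a non-negative constant plus $\langle f_i,\varphi\rangle$ for some $\varphi\geq0$. We call $\varphi$ the \emph{$i$th derivative} at the fixed arguments.

We identify a colouring $g\colon V\to[q]$ with the function $\one[g(v)=a]$. Let $g_1,\dots,g_L$ be such colourings and let $\bar g$ be their average. Then $\Lambda(\bar g,\dots,\bar g)$ is the expected weight when each $v$ independently takes its colour from a random $g_i$, so it is at least $\alpha$. In its multilinear expansion, the non-injective maps $\iota$ contribute at most $r^2/L$. Hence
\begin{equation}\label{eq:dense}
\alpha-r^2/L\leq\Phi(g_1,\dots,g_L)\leq1.
\end{equation}

A \emph{record} of length $i\in[L]$ is a sequence $T_1,\dots,T_i$ of subsets of $V$, each of size at most $\delta pN$, together with a label in $[L]$ and a colour in $[q]$ for each element of its \emph{support} $T_1\cup\dots\cup T_i$. A record determines colourings $g_1,\dots,g_i$ of $V$ recursively, as follows. Given $g_1,\dots,g_{i-1}$, put
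\[
f'_j(v,a)=\frac{L}{\gamma p}\one[v\in T_i,\ v\text{ has label }j\text{ and colour }a]\qquad\text{for }j>i,
\]
and let $\varphi'$ be the $i$th derivative at $g_1,\dots,g_{i-1},f'_{i+1},\dots,f'_L$. Let $g_i(v)$ be the least colour $a$ that minimises $\varphi'(v,a)$. We also associate with the record the function $m(v)=\min\{\varphi'(v,g_i(v)),\lambda\}$.

\begin{claim}\label{clm:records}
With probability at least $1-Le^{-c'pN}$, for every $i$, every record of length $i$ whose support lies in $R$ satisfies
\begin{equation}\label{eq:record}
\frac{L}{pN}\sum_{v\in R_i}m(v)\geq\frac1N\sum_{v\in V}m(v)-\eta.
\end{equation}
\end{claim}

\begin{proof}
Fix a record with support $T$ of size $t\leq t_0:=L\delta pN$. The elements of $T$ contribute at most $\lambda t_0/N\leq\eta/2$ to the right-hand side. So if~\eqref{eq:record} fails, then $\sum_{v\in R_i\setminus T}m(v)/\lambda$ falls at least $\eta pN/(2L\lambda)$ below its mean, which is at most $pN/L$. This event has probability at most $e^{-2c'pN}$ and is independent of the event $T\subseteq R$. There are at most $\binom Nt(2^LLq)^t$ records of each length with support of size $t$, and
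\[
\sum_{t\leq t_0}\binom Nt(2^LLq)^tp^t\leq\left(\frac{e2^LLq\,pN}{t_0}\right)^{t_0}\leq e^{c'pN}.
\]
A union bound completes the proof.
\end{proof}

For $v\notin A$, put $\rho(v,A)=Np^{-|A|}\pi(A\cup\{v\})$. Let
\[
Y_0=\frac1N\sum_{v\in V}\ \sum_{A,A'\subseteq R\setminus\{v\}}\rho(v,A)\rho(v,A'),
\]
and let $Y_1$ be the same sum restricted to the pairs with $A\cap A'\neq\emptyset$. Let $\cU$ be the event that $Y_0\leq\kappa$, that $Y_1\leq\kappa/C$, and that at most $4p^r|\cS|$ tuples of $\cS$ lie in $R$.

\begin{claim}\label{clm:U}
$\PP[\cU]\geq1/4$.
\end{claim}

\begin{proof}
A tuple has $2^r$ subsets, so $\sum_{A\supseteq F}\pi(A)\leq2^r\pi(F)$ for every $F$. Hence, for fixed $v$ and $F\subseteq V\setminus\{v\}$, the expected contribution to the inner sum of the pairs with $A\cap A'=F$ is at most
\[
p^{-|F|}\big(2^rN\pi(F\cup\{v\})\big)^2\leq4^rKC^{-|F|}\cdot N\pi(F\cup\{v\}).
\]
Since $\sum_FN\pi(F\cup\{v\})\leq2^rK$, we get $\Ex Y_0\leq\kappa/4$ and $\Ex Y_1\leq\kappa/(4C)$. By Markov's inequality, each of the three conditions fails with probability at most $1/4$.
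\end{proof}

\begin{claim}\label{clm:hybrid}
Suppose that $\cU$ and the conclusion of Claim~\ref{clm:records} hold, and that $|R|\leq2pN$. Then every colouring $\chi\colon R\to\NN$ satisfies $w(\chi)\geq(\alpha-\eps)p^r$.
\end{claim}

\begin{proof}
Map the colours of $\chi$ to $[q]$ independently and uniformly. The pattern of a given tuple changes with probability at most $r^2/q$. So, by $\cU$, there is $\chi'\colon R\to[q]$ with $w(\chi')\leq w(\chi)+4r^2p^r/q$. Put $f_i(v,a)=(L/p)\one[v\in R_i,\ \chi'(v)=a]$, and let $\bar f$ be the average of the $f_i$. Then
\begin{equation}\label{eq:sparse}
p^{-r}w(\chi')=\Lambda(\bar f,\dots,\bar f)\geq\Phi(f_1,\dots,f_L).
\end{equation}
We shall choose $T_1,\dots,T_L\subseteq R$ in turn, forming a record with the actual labels and the colours of $\chi'$, so that the numbers $\Phi_i=\Phi(g_1,\dots,g_i,f_{i+1},\dots,f_L)$ satisfy
\begin{equation}\label{eq:step}
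\Phi_{i-1}\geq(1-\eta)\Phi_i-3\eta\qquad\text{for all }i\in[L].
\end{equation}

Suppose that $T_1,\dots,T_{i-1}$ have been chosen, and let $\varphi$ be the $i$th derivative at $g_1,\dots,g_{i-1}$, $f_{i+1},\dots,f_L$. Grouping its terms according to the set $A=\{x_j:\iota(j)>i\}$, we obtain
\[
\varphi(v,a)=\sum_{A\subseteq R\setminus\{v\}}b_A(v,a),\qquad\text{where}\qquad0\leq b_A(v,a)\leq\rho(v,A).
\]
Indeed, for a tuple containing $A\cup\{v\}$, the labels on $A$ leave at most $L^{r-|A|}$ choices for $\iota$, and each choice gives a term of size at most $(L/p)^{|A|}$.

Let $T_i$ contain each element of $R$ independently with probability $\gamma$, and define $\varphi'$ as above. Then $\varphi'(v,a)=\sum_{A\subseteq T_i\setminus\{v\}}\gamma^{-|A|}b_A(v,a)$. So $\varphi'(v,a)$ has mean $\varphi(v,a)$ and variance at most $\gamma^{-r}\sum_{A\cap A'\neq\emptyset}b_A(v,a)b_{A'}(v,a)$. By the Cauchy--Schwarz inequality, the non-negative variable
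\[
\xi=\langle f_i,\varphi'\rangle+\frac1N\sum_{v,a}|\varphi'(v,a)-\varphi(v,a)|
\]
satisfies $\Ex\xi\leq\langle f_i,\varphi\rangle+q(\gamma^{-r}Y_1)^{1/2}\leq\langle f_i,\varphi\rangle+\eta$, as $C$ is large. By Markov's inequality, $|T_i|\leq\delta pN$ with probability at least $1-\eta$. We can therefore fix $T_i$ with $|T_i|\leq\delta pN$ and
\begin{equation}\label{eq:xi}
(1-\eta)\xi\leq\langle f_i,\varphi\rangle+\eta.
\end{equation}

For all $y,y'\geq0$ we have $y\leq\min\{y',\lambda\}+|y-y'|+y^2/\lambda$. We apply this with $y=\varphi(v,g_i(v))$ and $y'=\varphi'(v,g_i(v))$, and average over $v$. By~\eqref{eq:record} and the choice of $g_i$, the first term averages to at most $\langle f_i,\varphi'\rangle+\eta$. The last term averages to at most $Y_0/\lambda\leq\eta$. Hence $\langle g_i,\varphi\rangle\leq\xi+2\eta$. With~\eqref{eq:xi}, this gives $(1-\eta)\langle g_i,\varphi\rangle\leq\langle f_i,\varphi\rangle+3\eta$, which implies~\eqref{eq:step}.

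Iterating~\eqref{eq:step} and using $\Phi_L\leq1$, we find that $\Phi_0\geq\Phi_L-4\eta L$. By~\eqref{eq:dense} and~\eqref{eq:sparse},
\[
p^{-r}w(\chi)\geq\alpha-r^2/L-4\eta L-4r^2/q\geq\alpha-\eps.\qedhere
\]
\end{proof}

Let $\cB$ be the event that some colouring of $R$ has weight less than $(\alpha-\eps)p^r$. Both $\cB$ and $\cU$ depend only on $R$, and both are decreasing. Harris's inequality and the three claims give
\[
\PP[\cB]\leq4\PP[\cB\cap\cU]\leq4\big(Le^{-c'pN}+e^{-pN/3}\big)\leq e^{-c'pN/2}.\qedhere
\]
\end{proof}

\section{Booster sets}\label{sec:boost}

We return to the setting of Section~\ref{sec:sharpoverview}.

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
Take $\alpha$, $\eps$, $B$ and $p$ from Theorem~\ref{thm:Fri}. By part~\ref{Fri:1} and~\eqref{eq:window}, we have $p=\Theta(p_0)$, and a first moment calculation then shows that $B$ is sparse. The probability that $\bfg(n,p)$ satisfies the two inequalities in part~\ref{Fri:2} does not tend to $0$, since otherwise we could apply part~\ref{Fri:2} to the complementary property. We pass to a subsequence on which this probability is bounded away from $0$.

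Write $\mu(x)=\PP[\bfg(n,x)\in\cR]$. By the mean value theorem, there is $p'\in[\eps p/2,\eps p]$ such that $p_2:=p+p'-pp'$ satisfies $p_2\mu'(p_2)=O(1)$. Let $Z\sim\bfg(n,p)$ and $Y\sim\bfg(n,p')$ be independent, so that $Z\cup Y\sim\bfg(n,p_2)$. Let $\cC$ be the event that $Z\cup Y\notin\cR$. For an injection $h\colon V(B)\to[n]$, let $E_h$ be the event that $Z\cup h(B)\in\cR$. By monotonicity and symmetry, there is a constant $\beta_0>0$ with $\PP[E_h\cap\cC]\geq\beta_0$ for every $h$.

Fix an $M$-set $W$. Let $\cF$ be the information given by $Z-W$ and $Y-W$, and put $\theta=\PP[\cC\mid\cF]$. By Russo's formula and symmetry, each pair is pivotal for $\cR$ in $Z\cup Y$ with probability $\mu'(p_2)/\binom n2$. Applying the Efron--Stein inequality to the at most $Mn$ pairs that meet $W$, we obtain
\begin{equation}\label{eq:ES}
\Ex\big[(\one[\cC]-\theta)^2\big]\leq Mn\,p_2\mu'(p_2)\Big/\binom n2=o(1).
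\end{equation}

Let $j$ be the number of injections $h\colon V(B)\to W$. By symmetry, $\rho=\PP[E_h\mid\cF]$ is the same for all of them, and~\eqref{eq:ES} gives $\Ex[\rho\theta]\geq\beta_0-o(1)$. Given $\cF$, these events $E_h$ are increasing in the edges of $Z$ that meet $W$. So Harris's inequality gives $\PP[\bigcap_hE_h\mid\cF]\geq\rho^j$. By~\eqref{eq:ES} and Jensen's inequality,
\[
\PP\Big[\cC\cap\bigcap_hE_h\Big]\geq\Ex[\rho^j\theta]-o(1)\geq\Ex[(\rho\theta)^j]-o(1)\geq\beta_0^j-o(1).
\]
Put $\beta=\beta_0^j/3$ and average over $W$. We find that the product of $\PP[\cC\mid Z]$ and the proportion of $M$-sets that are $B$-booster sets for $Z$ has expectation at least $2\beta$. So, with probability at least $\beta$, both factors are at least $\beta$.
\end{proof}

\section{Colouring sparse graphs from lists}\label{sec:lists}

We first find edge-disjoint paths in $B$ such that every $\ell$-cycle contains one of them. We then colour these paths so as to rule out the canonical patterns.

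\begin{proof}[Proof of Lemma~\ref{lem:lists}]
As $\ell\geq11$, every non-empty subgraph of $B$ has average degree less than $9/4$. It follows that every such subgraph has a vertex of degree at most $1$, or a path of three vertices of degree $2$. Indeed, otherwise each vertex of degree $2$ has a neighbour of degree at least $3$. If each vertex starts with its degree as its charge, and each vertex of degree at least $3$ passes $1/4$ to each neighbour, then every vertex ends with charge at least $9/4$, which is impossible.

We can therefore partition $V(B)$ into \emph{pieces} $A_1,A_2,\dots$ with the following property. In $B_i=B-(A_1\cup\dots\cup A_{i-1})$, the piece $A_i$ is either a single vertex of degree at most $1$, or a path $xyz$ of three vertices of degree $2$. If $A_i$ meets an $\ell$-cycle of $B_i$, then it is of the second kind, and the edges of $B_i$ that meet it form a path $axyzb$, where $a$ and $b$ are distinct vertices in later pieces. We call this path a \emph{thread}. The threads are edge-disjoint. Every $\ell$-cycle of $B$ contains a thread, namely that of the first piece it meets.

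Let $M$ be large and let $\cL$ be as in the lemma. All lists are non-empty, so we may pick a \emph{default colour} from each. By Theorem~\ref{thm:ER} and Ramsey's theorem for hypergraphs, there is a vertex set $K$, as large as we wish in terms of $B$ and $\ell$, with two properties. First, the default colouring of $K$ is monochromatic, rainbow or lexicographic. Second, $K$ is \emph{homogeneous}: for a graph on at most four vertices of $K$, the set of patterns obtainable from the lists depends only on its isomorphism type as an ordered graph. From now on we work inside $K$.

\smallskip
\noindent\emph{Case 1: some path with three edges can be coloured $c,c',c$ with $c\neq c'$.}
Order $V(B)$ so that, in every thread, the vertices $a,x,y,z$ have the same relative order as the vertices of this path. This can be done by inserting the pieces from last to first. Embed $B$ in $K$ in this order. By homogeneity, each path $axyz$ can be coloured with the given pattern. Colour the remaining edges by default. Every $\ell$-cycle now has two disjoint edges of the same colour and is not monochromatic, so the colouring is good.

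\smallskip
\noindent\emph{Case 2: there is no such path.}
We claim that disjoint edges have disjoint lists. Suppose that two disjoint edges $uv$ and $u'v'$ share a colour $c$. Then the four edges between them have the list $\{c\}$. Applying the same reasoning to $uu'$ and $vv'$, we see that so do $uv$ and $u'v'$. By homogeneity this argument applies to every set of four vertices, so all lists equal $\{c\}$. But then no $\ell$-cycle in $K$ is $\cL$-colourable, a contradiction.

In particular, no $\ell$-cycle coloured from the lists is monochromatic. Call a vertex of a coloured cycle \emph{marked} if its two edges on the cycle have the same colour. Call the cycle \emph{tight} if it has two marked vertices at distance two along it. We shall find two copies of $B$, each coloured from the lists, such that
\begin{enumerate}[label={\rm(\Alph*)}]
\item\label{sch:A} in the first, every $\ell$-cycle is tight;
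\item\label{sch:B} in the second, every $\ell$-cycle has a marked vertex, but none is tight.
\end{enumerate}
Neither copy has a rainbow $\ell$-cycle. So the second is good if the lexicographic pattern of $\sigma$ is tight, and the first is good otherwise.

Suppose first that the default colouring is lexicographic. Then it contains a lexicographic copy of $B$ for any ordering of $V(B)$. In such a copy, a vertex of a cycle is marked exactly when it precedes both of its neighbours on the cycle. We order the pieces as $A_1,A_2,\dots$. If each three-vertex piece is ordered $x,z,y$, then $x$ and $z$ are marked on every cycle containing the thread $axyzb$, which gives~\ref{sch:A}. If each is ordered $y,x,z$, then $y$ is marked on every such cycle. In this second ordering, only the middle vertices $y$ have two later neighbours in $B$, and these neighbours lie in the piece of $y$. So no two marked vertices have a common later neighbour, which gives~\ref{sch:B}.

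It remains to treat a rainbow default colouring. A good colouring of an $\ell$-cycle in $K$ is not rainbow, so there is a cherry whose two lists intersect. By homogeneity, the same holds for every cherry whose centre has the same position (first, second or third) among its three vertices. Call these cherries \emph{usable}, and fix for each of them a \emph{special colour} that lies in both of its lists.

For~\ref{sch:A}, we \emph{select} the cherries $axy$ and $yzb$ of every thread. For~\ref{sch:B}, we select the cherry $xyz$ of every thread. In either case we can order $V(B)$ so that all selected cherries become usable: insert the pieces from last to first, and within a piece insert the centres of selected cherries last. Embed $B$ in this order, give each selected cherry its special colour, and colour the other edges by default. The first selection gives~\ref{sch:A} at once.

For~\ref{sch:B}, we choose the image of $V(B)$ with more care. The special colour of a usable cherry is the default colour of at most one edge. Call the cherry and this edge a \emph{clash} if together they span at least four vertices. A random $v(B)$-subset of $K$ contains at most $|K|^3(v(B)/|K|)^4<1$ clashes in expectation, so we can embed $B$ in a set without clashes. The selected cherries $xyz$ are vertex-disjoint, and so have distinct colours, and $xz$ is not an edge of $B$. Hence the colour classes are the selected cherries and single edges. Every $\ell$-cycle contains a selected cherry, and a tight cycle would contain two with a common vertex. This gives~\ref{sch:B}.
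\end{proof}

\begin{remark}
The lemma is false for $\ell=4$. Let $B=K_4$, let $\cL(uv)=\{u,v\}$, and let $\sigma$ list the vertices of $C_4$ in cyclic order. Colourings from these lists correspond to orientations. A coloured $4$-cycle is good exactly when each of its vertices is a source or a sink. This can be arranged for a single $4$-cycle, but not for all three $4$-cycles of $K_4$.
\end{remark}

\section{Extending good colourings}\label{sec:extend}

In this section we prove Lemma~\ref{lem:extend}. Throughout, $n$ is large and $Z$ is a fixed graph on $[n]$ with the properties in Lemma~\ref{lem:RG}\ref{RG:typ}. It suffices to show that $Z$ is not $(B,M,p',\beta)$-critical.

\subsection{Reduced colourings}
The edge set of $Z$ can have $e^{\Theta(D\log n)}$ partitions, and a union bound over these is the source of the logarithm in~\cite{AKMM}. We show that $e^{O(D)}$ colourings carry all the information we need.

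Let $\chi\colon E(Z)\to[n^2]$ be good. Two edges are \emph{linked} if they have the same colour and lie on a common $\ell$-cycle of $Z$. The connected components of this relation are the \emph{blocks}. A block is \emph{small} if it has at most $s$ edges, and \emph{large} otherwise. The \emph{reduction} $\psi$ of $\chi$ is obtained by giving each small block the colour $n^2+i$, where $i$ is the position of its first edge in a fixed enumeration of $E(Z)$. Under either colouring, two edges of an $\ell$-cycle have the same colour if and only if they lie in the same block. Hence $\psi$ is good and has the same blocks as $\chi$.

Let $\Psi$ be the set of all reductions. Only $O(D)$ pairs of edges lie on a common $\ell$-cycle, and there are $O(D/s)$ large blocks. Therefore
\begin{equation}\label{eq:Psi}
|\Psi|\leq2^{O(D)}(n^2)^{O(D/s)}=e^{O(D)}.
\end{equation}

Fix $\psi\in\Psi$ and a pair $e=uv$. Let $P(e)$ be the set of edges on the paths of length $\ell-1$ from $u$ to $v$ in $Z$. Let $S(e)$ be the union of $P(e)$ and the small blocks that meet it. Let $S^+(e)$ be the union of $S(e)$ and the $\ell$-cycles of $Z$ that share an edge with it. Then
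\[
|P(e)|\leq\ell s,\qquad|S(e)|\leq\ell s^2\qquad\text{and}\qquad|S^+(e)|\leq\ell^2s^3.
\]

\begin{definition}[Lists of a reduced colouring]
For $e\notin Z$, an \emph{extension of $\psi$ at $e$} is a colouring of $Z+e$ obtained from $\psi$ by giving $e$ a colour in $[n^2]$ and recolouring each small block that meets $P(e)$ with one colour in $[n^2]$. Let $\cL_\psi(e)$ be the set of colours that $e$ receives in good extensions. For $e\in Z$, let $\cL_\psi(e)=[n^2]$.
\end{definition}

Call an $M$-set $W$ \emph{$\psi$-separated} if its vertices are pairwise at distance at least $\ell-1$ in $Z$, and $S^+(e)\cap S(e')=\emptyset$ for all distinct $e,e'\in\binom W2$.

\begin{lemma}\label{lem:reduced}
The following statements hold.
\begin{enumerate}[label={\rm(\arabic*)}]
\item\label{red:1} If $\chi\colon E(Z\cup Y)\to[n^2]$ is good and $\psi$ is the reduction of its restriction to $Z$, then $\chi(e)\in\cL_\psi(e)$ for every $e\in Y$.
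\item\label{red:2} At most $\exp(s^4)$ different sets occur as lists $\cL_\psi(e)$.
\item\label{red:3} Uniformly in $\psi\in\Psi$, all but $o(n^M)$ of the $M$-sets are $\psi$-separated.
\item\label{red:4} If $W$ is $\psi$-separated and $F$ is an $\cL_\psi$-colourable graph on $W$, then $Z\cup F\notin\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{red:1}, let $e\in Y\setminus Z$, and give $e$ and the small blocks meeting $P(e)$ their colours under $\chi$. Every $\ell$-cycle of $Z+e$ then has the same pattern as under $\chi$, so this extension is good.

For~\ref{red:2}, note that whether an extension at $e$ is good depends only on its pattern on $S^+(e)+e$. So the colours of $[n^2]$ which $\psi$ does not use on $S^+(e)$ are interchangeable, and $\cL_\psi(e)$ contains all or none of them. Thus either $\cL_\psi(e)$ or its complement in $[n^2]$ has at most $\ell^2s^3$ elements. There are $\exp(O(s^3\log n))$ such sets.

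For~\ref{red:3}, observe that a ball of radius $\ell-2$ in $Z$ contains only an $O(n^{-1/(\ell-1)})$ proportion of the vertices. This deals with the distance condition. Next, let $S^*(e)$ be the union of $S^+(e)$ and the small blocks that meet it, so that $|S^*(e)|\leq\ell^2s^4$. If $S^+(e)$ meets $S(e')$, then $S^*(e)$ meets $P(e')$. In that case, a vertex of $e'\setminus e$ lies within distance $\ell-2$ of an end of an edge of $S^*(e)$. For a random $M$-set, this happens with probability $O(s^4n^{-1/(\ell-1)})=o(1)$.

For~\ref{red:4}, note that $F$ and $Z$ share no edge. Take a good colouring of $F$ from the lists. For each $e\in F$, choose a good extension at $e$ that gives $e$ this colour, and use it on $S(e)$. These sets are disjoint. Use $\psi$ on the rest of $Z$. An $\ell$-cycle of $Z$ meets at most one of the sets $S(e)$, so it is coloured as in $\psi$ or as in one of the chosen extensions. An $\ell$-cycle with edges in both $F$ and $Z$ consists, by the distance condition, of one edge $e\in F$ and a path in $P(e)$. It is therefore coloured as in the extension at $e$. Hence the colouring of $Z\cup F$ is good.
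\end{proof}

\subsection{Making the lists independent}
Lemma~\ref{lem:reduced}\ref{red:1} tells us about the few cycles in a random graph $Y$, and the colouring $\psi$ depends on $Y$. To pass to all the cycles in a booster set, we regard $\psi$ as random. We show that its lists become almost independent once the lists at a few vertices are revealed.

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Suppose that $Z$ is $(B,M,p',\beta)$-critical. Let $Y$ be distributed as $\bfg(n,p')$ conditioned on $Z\cup Y\notin\cR$, an event of probability at least $\beta$. For each outcome, fix a good colouring of $Z\cup Y$ with colours in $[n^2]$, and let $\psi\in\Psi$ be the reduction of its restriction to $Z$. This defines random lists $X_e=\cL_\psi(e)$ for all pairs $e$. By Lemma~\ref{lem:reduced}\ref{red:1},
\begin{equation}\label{eq:Ycycles}
\text{every $\ell$-cycle of $Y$ is $X$-colourable.}
\end{equation}

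For $t\geq2$, let $h(t)$ be the average, over all $t$-sets $A\subseteq[n]$ and pairs $e\subseteq A$, of
\[
\Ent\Big(X_e\ \Big|\ X_f:f\in\tbinom A2\setminus\{e\}\Big).
\]
The function $h$ is non-increasing, and $0\leq h\leq s^4$ by Lemma~\ref{lem:reduced}\ref{red:2}. By considering the multiples of $M$, we find $t\leq Ms^5$ with $h(t+2)-h(t+M)\leq1/s$. Independently of $Y$, choose disjoint sets $U$ and $W$ of sizes $t$ and $M$ uniformly at random.

For a set $A$ disjoint from $U$, let $\xi_A$ be the collection of lists $X_f$ with $f\subseteq U\cup A$ and $f\cap U\neq\emptyset$. For a pair $e$ disjoint from $U$, let $\mu_e$ be the conditional distribution of $X_e$ given $U$ and $\xi_e$. Write $X_W=(X_e)_{e\in\binom W2}$. Given $(U,W,\xi_W)$, let $\widetilde X_W$ consist of independent lists $\widetilde X_e\sim\mu_e$ for $e\in\binom W2$.

\begin{claim}\label{clm:pin}
The total variation distance between $(U,W,\xi_W,X_W)$ and $(U,W,\xi_W,\widetilde X_W)$ is $o(1)$.
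\end{claim}

\begin{proof}
For fixed $U$ and $W$, the Kullback--Leibler divergence of the first distribution from the second is
\[
\sum_{e\in\binom W2}\Ent(X_e\mid\xi_e)-\Ent(X_W\mid\xi_W).
\]
By the chain rule, $\Ent(X_W\mid\xi_W)$ is at least the sum, over $e\in\binom W2$, of the entropy of $X_e$ given the lists of all other pairs in $U\cup W$. Averaging over $U$ and $W$, we see that the divergence is at most $\binom M2\big(h(t+2)-h(t+M)\big)=o(1)$. The claim follows from Pinsker's inequality.
\end{proof}

Let $J$ be the number of $\ell$-cycles in $K_M$, and put $\zeta=\beta/(4J)$. By~\eqref{eq:Psi}, there is a constant $K$ such that $(U,\psi)$ takes at most $e^{(K-1)D}$ values. For the edge probability $p'$, take $\gamma$ from Lemma~\ref{lem:RG}\ref{RG:low} and then $\zeta'$ from Lemma~\ref{lem:RG}\ref{RG:up}. Set $\eta=\zeta\zeta'$. Call an $\ell$-cycle of $K_n-U$ \emph{unlikely} if, when its edges $e$ receive independent lists with distributions $\mu_e$, it is colourable with probability less than $\eta$.

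\begin{claim}\label{clm:unlikely}
The set $W$ spans an unlikely cycle with probability at most $\beta/2+o(1)$.
\end{claim}

\begin{proof}
Let $\cQ$ be the family of unlikely cycles, and let $\cQ'\subseteq\cQ$ consist of those that are $X$-colourable. Given $Y$ and $U$, a random $\ell$-cycle on $W$ is a uniformly random $\ell$-cycle of $K_n-U$. The probability that it is both unlikely and $\widetilde X_W$-colourable is at most $\eta$. So Claim~\ref{clm:pin} gives $\Ex\,d(\cQ')\leq\eta+o(1)$, and hence
\begin{equation}\label{eq:Qprime}
\PP[d(\cQ')>\zeta']\leq\zeta+o(1).
\end{equation}

The family $\cQ$ is determined by $U$ and the lists of the pairs that meet $U$. It therefore ranges over a fixed collection of at most $n^t\exp(tns^4)=\exp(O(ns^9))=e^{o(D)}$ families. The family $\cQ'$ is determined by $(U,\psi)$, so it ranges over a fixed collection of at most $e^{(K-1)D}$ families. We apply parts~\ref{RG:low} and~\ref{RG:up} of Lemma~\ref{lem:RG}, respectively, with a union bound over these collections. The conditioning on $Y$ increases probabilities by a factor of at most $1/\beta$, so a.a.s.
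\[
d(\cQ)\geq\zeta\ \Longrightarrow\ \nu_Y(\cQ)\geq\gamma D\qquad\text{and}\qquad\nu_Y(\cQ')\geq\gamma D\ \Longrightarrow\ d(\cQ')>\zeta'.
\]
By~\eqref{eq:Ycycles}, we have $\nu_Y(\cQ)=\nu_Y(\cQ')$. Together with~\eqref{eq:Qprime}, this shows that $\PP[d(\cQ)\geq\zeta]\leq\zeta+o(1)$, and so $\Ex\,d(\cQ)\leq2\zeta+o(1)$. As $t=o(n)$, the expected number of unlikely cycles on $W$ is at most $2\zeta J+o(1)=\beta/2+o(1)$.
\end{proof}

Call an assignment of lists to $\binom W2$ \emph{successful} if some copy of $B$ on vertices of $W$ is colourable from it.

\begin{claim}\label{clm:success}
Given any value of $(U,W,\xi_W)$ for which $W$ spans no unlikely cycle, $\widetilde X_W$ is successful with probability at least $\eta^JJ^{-M^2}$.
\end{claim}

\begin{proof}
Let $Q_1,\dots,Q_J$ be the $\ell$-cycles on $W$, and take independent copies $\widetilde X^1,\dots,\widetilde X^J$ of $\widetilde X_W$. With probability at least $\eta^J$, the cycle $Q_j$ is $\widetilde X^j$-colourable for every $j$. In that case, Lemma~\ref{lem:lists} applies to the lists $\bigcup_j\widetilde X^j_e$. It follows that there is a map $j\colon\binom W2\to[J]$ for which the assignment $e\mapsto\widetilde X^{j(e)}_e$ is successful. There are at most $J^{M^2}$ maps, and for each fixed map this assignment has the distribution of $\widetilde X_W$.
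\end{proof}

The set $W$ is a uniformly random $M$-set, so it is a $B$-booster set with probability at least $\beta$. By Claim~\ref{clm:unlikely}, with probability at least $\beta/3$ it is a $B$-booster set that spans no unlikely cycle. This event is determined by $(U,W,\xi_W)$. Claims~\ref{clm:success} and~\ref{clm:pin} now give
\[
\PP[W\text{ is a $B$-booster set and }X_W\text{ is successful}]\geq\frac\beta3\,\eta^JJ^{-M^2}-o(1).
\]
Since $W$ is independent of $\psi$, it is a.a.s.\ $\psi$-separated by Lemma~\ref{lem:reduced}\ref{red:3}. So for some $\psi\in\Psi$ there is a $\psi$-separated $B$-booster set that carries an $\cL_\psi$-colourable copy $F$ of $B$. Lemma~\ref{lem:reduced}\ref{red:4} gives $Z\cup F\notin\cR$, contrary to the definition of a booster set.
\end{proof}

\end{document}
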